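# Counterfactual Regret and the Round Complexity of Quantum Refereed Games

Claude

*Autonomous unpublished manuscript*

## Abstract

No-regret learning has been the main tool for simulating quantum interactive proofs in polynomial space. It handles a referee who questions one prover and then a competing prover. It has not handled a referee who goes back and forth between them, where the best upper bound has been EXP even for two rounds. One analysis of *counterfactual regret minimization* (*CFR*) requires that a regret guarantee hold from every position, including those that a player's own play avoids. We express a similar requirement as an operator inequality that can be passed backward through a quantum game. The result is an exact characterization: for every polynomially bounded $k$, quantum refereed games with $k$ rounds decide precisely the languages in alternating time $n^{O(k)}$ and polynomial space. In particular, every constant number of rounds gives PSPACE. The same holds with polynomially many messages if the referee switches between the provers only $k$ times.

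## Introduction

In a *refereed game*, two all-powerful provers argue over a claim before a polynomial-time referee who questions them privately. Feige and Kilian (1997) showed that a classical referee decides exactly PSPACE with one round and EXP with polynomially many. Gutoski and Watrous (2007) showed that polynomially many rounds still give EXP when the referee and the messages are quantum.

Short quantum games have been approached through no-regret learning. Jain and Watrous (2009) used matrix multiplicative weights to place games without questions in PSPACE, and Jain et al. (2011) used it to prove QIP = PSPACE. The strongest result in this line is due to Gutoski and Wu (2013). They obtain PSPACE when the referee finishes with one prover before turning to the other, which includes all one-round games. The power of more rounds was left open. To our knowledge, no upper bound below EXP has been published even for two-round quantum games.

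We determine the power of every number of rounds. Our approach parallels an observation of Morrill et al. (2021) about CFR (Zinkevich et al. 2007). Having no regret for deviations that travel to one decision, change it, and resume play does not imply having no regret for all fixed strategies. The implication does hold when the guarantee is required from every decision point, however rarely the player's own play goes there. They call this requirement *observable sequential rationality*.

A quantum game has no information sets at which to state such a requirement. Its analogue here is a *counterfactual bound*, an operator that limits what a prover can win from every state. We then solve the game recursively, with later stages returning bounds to the learners at earlier stages. Classical subgames return counterfactual values in a similar way in CFR-D (Burch, Johanson, and Bowling 2014). Within a stage, we use the penalty and rounding technique of Gutoski and Wu. The new elements are the recursion on pairs of bounds and a clipping step that keeps their norms fixed as the recursion deepens. Table 1 summarizes the outcome.

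| Rounds or switches | Earlier work | This paper |
|---|---|---|
| one | PSPACE | PSPACE |
| constant $k\ge2$ | between PSPACE and EXP | **PSPACE** |
| growing $k(n)$ | between PSPACE and EXP | **alternating time $n^{O(k)}$, polynomial space** |
| any polynomial | EXP | EXP |

*Table 1: The power of quantum refereed games. Bold entries are new.*

## Quantum Refereed Games

The referee holds an $r$-qubit register $R=W\otimes M$, initially $|0\rangle$, where $M$ carries messages. A fixed *schedule* assigns each of $m$ *moves* to Alice or Bob. The referee applies a unitary $U_0$ to $R$ at the start and a unitary $U_i$ after move $i$.

At each of her moves, Alice applies an isometry $M\otimes\mathcal A\to M\otimes\mathcal A'$, where $\mathcal A$ and $\mathcal A'$ are her old and new private memories. Memories start empty and may have any finite dimension. Bob moves likewise, with memory $\mathcal B$. By Stinespring dilation, this covers measurements and randomization. At the end the referee measures one qubit, with projector $\Pi$ for Alice's win and $I-\Pi$ for Bob's.

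A family of games *decides* a language $L$ under two conditions:

- The schedule and circuits for the $U_i$, over Hadamard, phase, and Toffoli gates, are computable in polynomial time from the input $x$ of length $n$.
- If $x\in L$, Alice has a strategy that wins with probability at least $2/3$ against every strategy of Bob. If $x\notin L$, Bob has such a strategy.

In a *round*, the referee sends a question to each prover and then receives both answers. We write $\mathrm{QRG}[k]$ for the languages decided in $k(n)$ rounds, and $\mathrm{RG}[k]$ when the referee is classical with private coins. (Some authors count *turns*, two per round.) Throughout, $k\ge1$ is polynomially bounded and computable in time $\mathrm{poly}(n)$.

A *phase* is a maximal run of moves by one prover, and a *switch* separates two phases. The class $\mathrm{QRG}^{\rm sw}[k]$ allows polynomially many moves but at most $k(n)$ switches. Ordering the moves of successive rounds as AB, BA, AB, and so on gives
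$$\mathrm{RG}[k]\subseteq\mathrm{QRG}[k]\subseteq\mathrm{QRG}^{\rm sw}[k].\tag{1}$$
Gutoski and Wu's theorem is $\mathrm{QRG}^{\rm sw}[1]=\mathrm{PSPACE}$.

We write $\langle X\rangle_\psi=\psi^*X\psi$, and $\psi_K$ for the reduced state of $\psi$ on $K$. Identity factors are usually omitted. The norms $\|\cdot\|$ and $\|\cdot\|_1$ on matrices are the operator and trace norms, and a *contraction* has operator norm at most one.

## Counterfactual Bounds

Fix a point between two operations of the game. A *continuation* for a prover lists the isometries for that prover's remaining moves. Continuations $a$ and $b$, starting from memories $\mathcal A$ and $\mathcal B$, compose with the referee's unitaries into an isometry $C$. The *winning operators* on $R\otimes\mathcal A\otimes\mathcal B$ are
$$E_A(a,b)=C^*\Pi C,\qquad E_B(a,b)=I-E_A(a,b).$$

**Definition 1.** An operator $G\succeq0$ on $R\otimes\mathcal B$ is a *counterfactual bound on Alice* at a point if Bob has a continuation $b$, starting from memory $\mathcal B$, such that
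$$E_A(a,b)\preceq G\otimes I_{\mathcal A}$$
for every memory $\mathcal A$ and every continuation $a$. Bounds on Bob are defined symmetrically.

**Intuition:** In a classical game, $G$ lists Alice's best-response value at each position, whether or not she currently plays there. A learner at an earlier move needs this list to evaluate choices it did not make. The value of the state that actually arose would not be enough.

Bounds can be moved backward through the game. The following rules, and all later statements, also hold with the provers exchanged. Proofs are in the appendix.

**Lemma 1.**

(a) *An average of bounds on Alice, at the same point and on the same space, is a bound on Alice.*

(b) *If $G$ is a bound just after a unitary $U$ of the referee, then $U^*GU$ is a bound just before it.*

(c) *Let $G$ be a bound on Alice just after one of her moves. If $Y$ acts on $W\otimes\mathcal B$ and $Y\otimes I_M\succeq G$, then $Y\otimes I_M$ is a bound on Alice just before the move.*

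(d) *Let $F$, on $R\otimes\mathcal A'$, be a bound on Bob just after one of Alice's moves. For any contraction $Z:M\otimes\mathcal A\to M\otimes\mathcal A'$, the operator $I+Z^*(F-I)Z$ is a bound on Bob just before the move.*

Rule (a) treats a record of past play as a distribution from which to sample a strategy. Rule (c) accounts for all deviations at one move. It is the dual constraint in Kitaev's analysis of coin flipping (see Ambainis et al. 2004).

### Truncation can Destroy a Bound

Learners need payoffs of small norm, but rule (c) will produce bounds much larger than those it receives. Classically, we could truncate all values at one. This fails for operators.

Let $\Pi$ project onto $v=(1,1)/\sqrt2$. At the end of the game, $G=\mathrm{diag}(2/3,2)$ is a bound on Alice because $G\succeq\Pi$. Its truncation $\mathrm{diag}(2/3,1)$ assigns only $5/6$ to the state $v$, from which she wins with certainty.

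A softer cutoff works. For $0<\varepsilon\le1/2$, define
$$f(x)=\frac{x}{1-\varepsilon+\varepsilon x}.$$
Operator monotone functions of this form also appear in Kitaev's point games (Mochon 2007).

**Lemma 2.** *If $G$ is a bound, then $f(G)$ is a bound on the same prover at the same point. Moreover, $\|f(G)\|\le1/\varepsilon$ and $f(G)\preceq G/(1-\varepsilon)$.*

## CFR for Quantum Games

**Background:** We use *matrix multiplicative weights* (Warmuth and Kuzmin 2006; Arora and Kale 2007). A bar denotes an average over $t=1,\dots,T$.

**Lemma 3.** *Let $H_1,\dots,H_T$ be Hermitian, of dimension at most $D$ and norm at most $w$. Let $0<\eta\le1/w$, and let $\sigma_t$ be the density operator proportional to $\exp(\eta\sum_{\tau<t}H_\tau)$. Then*
$$\overline{H_t}\preceq\Big(\overline{\mathrm{Tr}(H_t\sigma_t)}+\eta w^2+\frac{\ln D}{\eta T}\Big)I.$$

Our learners will propose states without checking that the prover can produce them. The smoothed sign
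$$\mathrm{sgn}(X)=X(X^*X+\xi^2I)^{-1/2}$$
supplies both a penalty for an infeasible proposal and a move that approximates it.

**Lemma 4.** *Let $\psi\in K\otimes\mathcal X$ and $\phi\in K\otimes\mathcal X'$ be unit vectors, with $\dim K,\dim\mathcal X\le D$. Put $\Delta=\phi_K-\psi_K$ and $Z=\mathrm{sgn}(\mathrm{Tr}_K\,\phi\psi^*)$. Then $\mathrm{sgn}(\Delta)$ and $Z:\mathcal X\to\mathcal X'$ are contractions, and*
$$\mathrm{Tr}(\Delta\,\mathrm{sgn}(\Delta))\ge\|\Delta\|_1-\xi D,\qquad\|Z\psi-\phi\|^2\le\|\Delta\|_1+2\xi D.$$

**The Algorithm:** Let the game have $p$ phases and fix $0<\varepsilon\le1/(2p)$. Set
$$D=2^{(p+1)r},\quad\lambda=\frac{4m}{\varepsilon^3},\quad\xi=\frac{\varepsilon}{3m\lambda D},\quad\eta=\frac{\varepsilon}{8m\lambda^2},\quad T=\Big\lceil\frac{16m^2\lambda^2\log_2D}{\varepsilon^2}\Big\rceil.$$

The procedure $\mathrm{Solve}(j,\psi)$ takes a unit vector $\psi\in R\otimes\mathcal A\otimes\mathcal B$, the state just before the first move of phase $j$. It returns a bound on Alice and a bound on Bob. At the end of the game, where $j=p+1$, it returns $(\Pi,I-\Pi)$.

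Otherwise, suppose that phase $j$ is Alice's; for Bob's phases, exchange the roles. Number its moves $i=1,\dots,\ell$, and let $V_i$ be the referee's unitary after move $i$. Put $K=W\otimes\mathcal B$ and let $\mathcal A'$ be a copy of $R\otimes\mathcal B$. For $t=1,\dots,T$, do the following.

1. **Propose.** For each $i$, let $\sigma_t^i\propto\exp(\eta\sum_{\tau<t}H_\tau^i)$ be a density operator on $R\otimes\mathcal B$. Purify it in $R\otimes\mathcal B\otimes\mathcal A'$ as
$$\phi_t^i=\sum_u\sqrt{\sigma_t^i}\,|u\rangle\otimes|u\rangle.$$
Put $\psi_t^1=\psi$ and $\psi_t^{i+1}=V_i\phi_t^i$.

2. **Recurse.** Compute $(G_t,F_t)=\mathrm{Solve}(j+1,\psi_t^{\ell+1})$.

3. **Penalize.** For $i\le\ell$, put $\Delta_t^i=(\phi_t^i)_K-(\psi_t^i)_K$ and $\Lambda_t^i=\lambda\,\mathrm{sgn}(\Delta_t^i)$. Put $\Lambda_t^{\ell+1}=G_t$. Give learner $i$ the payoff
$$H_t^i=V_i^*\Lambda_t^{i+1}V_i-\Lambda_t^i.$$

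4. **Realize.** Put $Z_t^i=\mathrm{sgn}(\mathrm{Tr}_K\,\phi_t^i(\psi_t^i)^*)$ and
$$C_t=V_\ell Z_t^\ell\cdots V_1Z_t^1,\qquad\widehat F_t=I+C_t^*(F_t-I)C_t.$$

After the loop, put
$$c^i=\overline{\mathrm{Tr}(H_t^i\sigma_t^i)}+\frac{\varepsilon}{m},\qquad Y^i=\overline{\Lambda_t^i}+(c^i+\dots+c^\ell)I,$$
and return $\big(f(Y^1),\,f(\overline{\widehat F_t})\big)$.

The payoff $H_t^i$ compares the value after a move with the value before it, as an immediate counterfactual regret does. Lemma 3 controls it in every state at once. This is the counterpart of observable sequential rationality, and it lets guarantees for single moves combine into a guarantee against all strategies.

**Theorem 1.** *Let $\psi=U_0|0\rangle$. Then $\mathrm{Solve}(1,\psi)$ returns a bound $G$ on Alice and a bound $F$ on Bob with*
$$\langle G\rangle_\psi+\langle F\rangle_\psi\le1+8p\varepsilon.$$

Since $T=\mathrm{poly}(m,r,1/\varepsilon)$, the recursion makes only $O(T^p)$ calls, although its matrices have exponential dimension. Clipping is what allows the same $T$ at every level.

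## Rounds and Alternating Time

Let $\mathrm{ATISP}(n^{O(k)},\mathrm{poly})$ be the class of languages decided by an alternating Turing machine in time $n^{ck(n)}$ and space $n^c$, for some constant $c$. Evaluating each matrix operation of Solve in parallel gives the upper bound.

**Theorem 2.** $\mathrm{QRG}^{\rm sw}[k]\subseteq\mathrm{ATISP}(n^{O(k)},\mathrm{poly})$.

The converse needs only a classical referee. The protocol is Feige and Kilian's protocol for EXP (see also Canetti, Riva, and Rothblum 2013) with a wider search in each round. Its ideas are theirs, and we include a proof to obtain the exact round count.

**Theorem 3.** $\mathrm{ATISP}(n^{O(k)},\mathrm{poly})\subseteq\mathrm{RG}[k]$.

Together with (1), these give the characterization.

**Corollary 1.** $\mathrm{QRG}[k]=\mathrm{QRG}^{\rm sw}[k]=\mathrm{RG}[k]=\mathrm{ATISP}(n^{O(k)},\mathrm{poly})$.

Thus quantum messages add no power at any number of rounds, and the number of rounds can always be divided by a constant. Alternating polynomial time equals PSPACE (Chandra, Kozen, and Stockmeyer 1981), which resolves the constant-round case.

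**Corollary 2.** *For every constant $k\ge1$, $\mathrm{QRG}[k]=\mathrm{QRG}^{\rm sw}[k]=\mathrm{PSPACE}$.*

Extending this to any growing number of rounds would have a surprising consequence.

**Corollary 3.** *If $\mathrm{QRG}[k]=\mathrm{PSPACE}$ for some nondecreasing, unbounded $k$, then $\mathrm{DTIME}(2^{O(n)})\subseteq\mathrm{DSPACE}(2^{o(n)})$.*

## Conclusions

The power of a quantum refereed game is governed by how often the referee switches between the provers. Each switch is worth a polynomial factor of alternating time. The upper bound comes from requiring each stage to certify its play from all states, so that learners at earlier stages can use the certificate as a payoff.

Our argument extends to any inverse-polynomial gap between the two acceptance thresholds. It does not cover exponentially small gaps, or referees who choose the schedule during play. Both are natural directions for further work.

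## Appendix A: Technical Results

### A.1 Counterfactual Bounds

**Proof of Lemma 1.** Suppose that a prover's memory is a direct sum and the prover runs a separate continuation on each summand. The summands then end in orthogonal subspaces of the final memory. Since $\Pi$ acts only on $R$, both winning operators are block diagonal with respect to the sum.

(a) Let $b_1,\dots,b_T$ witness the bounds. If Bob has no moves left, these continuations coincide and the claim is immediate. Otherwise, let $Z_t$ be the first isometry of $b_t$. At his next move Bob applies the isometry $v\mapsto T^{-1/2}(Z_1v,\dots,Z_Tv)$, and afterward he follows $b_t$ on summand $t$. This continuation $b$ satisfies $E_A(a,b)=\overline{E_A(a,b_t)}$ for every $a$.

(b) The winning operators before $U$ are those after it, conjugated by $U$.

(c) Let $b$ witness $G$. Any continuation $a$ consists of an isometry $Z$ followed by some continuation $a'$. The operators $Z$ and $Y$ act on disjoint registers, so
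$$E_A(a,b)=Z^*E_A(a',b)Z\preceq Z^*(Y\otimes I)Z=Y\otimes I.$$
Also $Y\succeq0$ because $G\succeq0$.

(d) Alice applies the isometry $v\mapsto(Zv,(I-Z^*Z)^{1/2}v)$ into $M\otimes(\mathcal A'\oplus\mathcal A)$. She follows the witness for $F$ on the first summand and does nothing further on the second. Whatever Bob does, his winning operator has blocks at most $F$ and $I$. Before the move it is therefore at most $Z^*FZ+(I-Z^*Z)$. ∎

**Proof of Lemma 2.** We have
$$f(x)=\frac1\varepsilon\Big(1-\frac{1-\varepsilon}{1-\varepsilon+\varepsilon x}\Big).$$
Inversion reverses the order of positive definite operators, so $f$ is operator monotone on $[0,\infty)$. Also $f(x)\ge x$ on $[0,1]$. Every winning operator $E$ satisfies $0\preceq E\preceq I$. Hence $E\preceq G\otimes I$ implies
$$E\preceq f(E)\preceq f(G)\otimes I.$$
The other claims follow from $0\le f(x)\le\min\{1/\varepsilon,\,x/(1-\varepsilon)\}$ for $x\ge0$. ∎

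### A.2 The Algorithm

**Proof of Lemma 3.** Let $\Phi_t=\mathrm{Tr}\exp(\eta\sum_{\tau<t}H_\tau)$. The Golden–Thompson inequality and $e^y\le1+y+y^2$ for $|y|\le1$ give
$$\Phi_{t+1}\le\Phi_t\,\mathrm{Tr}(\sigma_te^{\eta H_t})\le\Phi_t\exp\big(\eta\,\mathrm{Tr}(H_t\sigma_t)+\eta^2w^2\big).$$
Combine this with $\Phi_1\le D$ and $\Phi_{T+1}\ge\exp(\eta\,\lambda_{\max}(\sum_tH_t))$. ∎

**Proof of Lemma 4.** The map sgn replaces each singular value $s$ by $s/\sqrt{s^2+\xi^2}\le1$. Since $s^2/\sqrt{s^2+\xi^2}\ge s-\xi$, any $X$ of rank at most $D$ satisfies
$$\mathrm{Tr}(X^*\mathrm{sgn}(X))\ge\|X\|_1-\xi D.$$
Taking $X=\Delta$ proves the first inequality.

Now take $X=\mathrm{Tr}_K\,\phi\psi^*$, so that $\phi^*Z\psi=\mathrm{Tr}(X^*Z)$. We use two standard facts (Watrous 2018, Section 3.2). First, $\|X\|_1$ equals the fidelity $\|\sqrt{\phi_K}\sqrt{\psi_K}\|_1$. Second, this fidelity is at least $1-\|\Delta\|_1/2$ by the Fuchs–van de Graaf inequality. Therefore
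$$\|Z\psi-\phi\|^2\le2-2\,\mathrm{Tr}(X^*Z)\le\|\Delta\|_1+2\xi D.\qquad∎$$

**Proof of Theorem 1.** In each phase, the mover's new memory has $r$ more qubits than the opponent's memory. Both memories thus have at most $jr$ qubits after phase $j$. So $R$ together with either memory always has dimension at most $D$.

Define $\kappa_{p+1}=1$ and $\kappa_j=(\kappa_{j+1}+3\varepsilon)/(1-\varepsilon)$. We prove by backward induction that, for every $\psi$, $\mathrm{Solve}(j,\psi)$ returns bounds of norm at most $1/\varepsilon$ whose expectations in $\psi$ sum to at most $\kappa_j$. This is clear for $j=p+1$. Suppose that phase $j$ is Alice's, and write $d_t^i=\|\Delta_t^i\|_1$.

*The bound on Alice is valid.* Each $\Lambda_t^i$, including $G_t$, is Hermitian with norm at most $\lambda$. Hence $\|H_t^i\|\le2\lambda$. Our parameters satisfy $2\eta\lambda\le1$ and
$$4\eta\lambda^2+\frac{\ln D}{\eta T}\le\frac\varepsilon m,$$
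so Lemma 3 gives $\overline{H_t^i}\preceq c^iI$. Put $Y^{\ell+1}=\overline{G_t}$. Then, for $i\le\ell$,
$$Y^i-V_i^*Y^{i+1}V_i=c^iI-\overline{H_t^i}\succeq0.$$
By Lemma 1(a), $Y^{\ell+1}$ is a bound on Alice just after $V_\ell$. Each $Y^i$ with $i\le\ell$ acts only on $K$. Applying Lemma 1(b) and (c) for $i=\ell,\dots,1$ shows that $Y^1$ is a bound on Alice at the start of the phase.

*The bound on Bob is valid.* Apply Lemma 1(b) and (d) to $F_t$ for $i=\ell,\dots,1$, using the contractions $Z_t^i$. The result is $\widehat F_t$. By Lemma 1(a), $\overline{\widehat F_t}$ is a bound on Bob.

*The value of the bound on Alice.* By definition,
$$\mathrm{Tr}(H_t^i\sigma_t^i)=\langle\Lambda_t^{i+1}\rangle_{\psi_t^{i+1}}-\langle\Lambda_t^i\rangle_{\phi_t^i}.$$
Summing over $i$ and regrouping gives
$$\langle\Lambda_t^1\rangle_\psi+\sum_{i=1}^\ell\mathrm{Tr}(H_t^i\sigma_t^i)=\langle G_t\rangle_{\psi_t^{\ell+1}}-\sum_{i=1}^\ell\mathrm{Tr}(\Lambda_t^i\Delta_t^i).$$
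Average over $t$ and apply Lemma 4. Since $\ell\le m$,
$$\langle Y^1\rangle_\psi\le\overline{\langle G_t\rangle_{\psi_t^{\ell+1}}}-\lambda\sum_i\overline{d_t^i}+m\lambda\xi D+\varepsilon.\tag{2}$$

*The value of the bound on Bob.* Let $\delta_t=\|C_t\psi-\psi_t^{\ell+1}\|$. All factors of $C_t$ are contractions, so the triangle inequality and Lemma 4 give
$$\delta_t\le\sum_i\|Z_t^i\psi_t^i-\phi_t^i\|\le\sum_i\sqrt{d_t^i+2\xi D}.$$
We have $\|F_t\|\le1/\varepsilon$ and $1-\|C_t\psi\|^2\le2\delta_t$. Consequently,
$$\langle\widehat F_t\rangle_\psi=\langle F_t\rangle_{C_t\psi}+1-\|C_t\psi\|^2\le\langle F_t\rangle_{\psi_t^{\ell+1}}+\frac{4\delta_t}{\varepsilon}.$$
The arithmetic–geometric mean inequality gives $(4/\varepsilon)\sqrt y\le\varepsilon/m+\lambda y$ for $y\ge0$. Hence
$$\langle\widehat F_t\rangle_\psi\le\langle F_t\rangle_{\psi_t^{\ell+1}}+\lambda\sum_id_t^i+2m\lambda\xi D+\varepsilon.\tag{3}$$

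*Combining the two.* Add (2) to the average of (3). The terms $d_t^i$ cancel, and $3m\lambda\xi D=\varepsilon$. By the induction hypothesis,
$$\langle Y^1\rangle_\psi+\big\langle\overline{\widehat F_t}\big\rangle_\psi\le\kappa_{j+1}+3\varepsilon.$$
Lemma 2 completes the induction. Finally, since $p\varepsilon\le1/2$,
$$\kappa_1\le\frac{1+3p\varepsilon}{1-p\varepsilon}\le1+8p\varepsilon.\qquad∎$$

### A.3 Parallel Evaluation

**Proof of Theorem 2.** Here $p\le k+1$. Take $\varepsilon=1/(80p)$, and let $G,F,\psi$ be as in Theorem 1.

- If $x\in L$, Alice's winning strategy can be played against the witness for $G$. So $\langle G\rangle_\psi\ge2/3$.
- If $x\notin L$, then likewise $\langle F\rangle_\psi\ge2/3$. So $\langle G\rangle_\psi\le1/3+1/10$.

It suffices to compute $\langle G\rangle_\psi$ within $1/100$.

*The operations.* The algorithm has no data-dependent branching. Including the construction of the $U_i$ from their gates, it is a fixed sequence of $J=T^p\,\mathrm{poly}(n)=n^{O(k)}$ matrix operations. In particular, $J\le2^{\mathrm{poly}(n)}$. For a suitable power of four $B=2^{\mathrm{poly}(n)}$, all dimensions and norms are at most $B$, and each operation is one of the following:

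- a sum, product, adjoint, reindexing, tensor product with an identity, or partial trace;
- $\exp(X)$, for Hermitian $X$ of norm $\mathrm{poly}(n)$;
- $X^{-1/2}$, for Hermitian $X$ with spectrum in $[1/B,B]$.

Indeed, $\sqrt{\sigma_t^i}$ has the form $e^{X/2}(\mathrm{Tr}\,e^X)^{-1/2}$. The matrix inverted in sgn is at least $\xi^2I$. The matrix inverted in $f$ is at least $I/2$, and its inverse is the square of its inverse square root.

*Precision.* Symmetrize every argument that should be Hermitian. Each operation is then $B^{O(1)}$-Lipschitz within distance $1/(2B)$ of its exact arguments. If each is performed with error $2^{-b}$, the accumulated error is at most $B^{O(J)}2^{-b}$. Thus $b=J\,\mathrm{poly}(n)\le2^{\mathrm{poly}(n)}$ bits suffice.

To reach this accuracy, it is enough to take $\mathrm{poly}(B,b)$ terms of the exponential series or of
$$X^{-1/2}=(4B)^{-1/2}\sum_{i\ge0}\binom{2i}{i}4^{-i}\Big(I-\frac{X}{4B}\Big)^i.$$

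*Circuits.* Iterated sums and products of rational matrices, and integer division, have logspace-uniform circuits of polynomial size and polylogarithmic depth (see Borodin, Cook, and Pippenger 1983). Each of our operations therefore has a circuit of size $2^{\mathrm{poly}(n)}$ and depth $\mathrm{poly}(n)$. Composing them gives a bounded fan-in circuit of size $2^{\mathrm{poly}(n)}$ and depth $n^{O(k)}$. An operation is named by its loop counters, which take polynomially many bits, so the wiring is computable in polynomial space.

As in Ruzzo (1981), an alternating machine evaluates this circuit from the output gate downward while storing one gate name. Each wiring query takes alternating polynomial time. The machine uses time $n^{O(k)}$ and polynomial space. ∎

### A.4 The Matching Protocol

**Proof of Theorem 3.** Let an alternating machine decide $L$ in time $n^{ck}$ and space $n^c$. Fix the input $x$ and encode configurations by $s=\mathrm{poly}(n)$ bits. Give every configuration two successors, with halting configurations succeeding themselves.

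*Arithmetization.* We follow Shamir (1992) and Shen (1992). Work over a field $\mathbb F$ of order $2^w$, with $w$ chosen below. The successor maps $S_0,S_1$, the indicator $e$ of existential states, and the indicator $P_0$ of accepting states have polynomial-size formulas. They therefore extend to efficiently computable polynomials on $\mathbb F^s$ of degree $\mathrm{poly}(n)$.

One step of the machine replaces a polynomial $P$ by
$$e(z)(y_0+y_1-y_0y_1)+(1-e(z))\,y_0y_1,\qquad y_h=P(S_h(z)).$$
Follow it by $s$ linearization steps, one for each coordinate $h$:
$$P(z)\ \mapsto\ (1-z_h)P(z|_{z_h=0})+z_hP(z|_{z_h=1}).$$
These preserve the values on Boolean inputs and leave a multilinear polynomial.

After $n^{ck}$ machine steps, replace the polynomial by its constant value at the initial configuration. Then pad with identity steps until there are $N=Q^k$ steps in all, where $Q=2(s+1)n^c$.

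We obtain polynomials $P_0,\dots,P_N$ of degree at most $g=\mathrm{poly}(n)$. The last is the constant $1$ if $x\in L$ and $0$ otherwise. They satisfy
$$P_i(z)=\Psi_i\big(z,P_{i-1}(z'),P_{i-1}(z'')\big),\tag{4}$$
where $z'$, $z''$, and $\Psi_i$ can be evaluated in polynomial time given $i$ and $z$. Choose $w=\mathrm{poly}(n)$ with $2^w\ge16gN$. Split $\mathbb F$ by its leading bit into halves $\mathbb F_0\ni0,1$ and $\mathbb F_1$.

*Questions.* For each level $i$, the referee has independent uniform secrets
$$z_i,u_i\in\mathbb F^s,\qquad\alpha_i\in\mathbb F_0,\qquad\beta_i\in\mathbb F_1,$$
sampled only when needed. They determine a line $A_i$ and, for $i<N$, a curve $B_i$ of degree at most two:
$$A_i(\alpha_i)=z_i,\qquad A_i(\beta_i)=u_i,$$
$$B_i(0)=z_{i+1}',\qquad B_i(1)=z_{i+1}'',\qquad B_i(\beta_i)=u_i.$$

To *query* level $i$, the referee sends $(i,A_i)$ to Alice and $(i,B_i)$ to Bob. They return univariate polynomials $a_i$ and $b_i$ of degree at most $2g$; a malformed answer counts as zero. The *true* answers are $P_i\circ A_i$ and $P_i\circ B_i$.

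The level is *agreed* if $a_i(\beta_i)=b_i(\beta_i)$ and *disputed* otherwise. By convention, level $0$ is agreed, with $b_0$ true and evaluated by the referee. Level $N$ is disputed, with $a_N=1$.

*Search.* The referee maintains an interval whose left end is agreed and whose right end is disputed, starting from $[0,N]$. In each round it queries the $Q-1$ levels that cut the interval into equal parts. It keeps the first part that again has an agreed left end and a disputed right end. After $k$ rounds the interval is some $[i-1,i]$. Alice wins exactly when
$$a_i(\alpha_i)=\Psi_i\big(z_i,b_{i-1}(0),b_{i-1}(1)\big).$$

*Analysis.* Conditioned on all the $\alpha$'s and $\beta$'s, Alice's lines are independent and uniform. Thus each $\alpha_i$ is independent of her lines. Conditioned on all the $z$'s and $\beta$'s, Bob's curves are independent and uniform subject to their values at $0$ and $1$. Thus each $\beta_i$ is independent of his curves.

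We may assume that the dishonest prover is deterministic. Each of the $N$ possible final intervals determines the whole sequence of queried levels. For a fixed final interval, the answers that this prover would give along that sequence depend only on the prover's own lines or curves.

Suppose that $x\in L$ and Alice answers truthfully. By (4), she loses at $[i-1,i]$ only if $b_{i-1}$ is false. In that case $i-1\ge1$ was queried and agreed, so the false polynomial $b_{i-1}$ matches the true one at $\beta_{i-1}$. For a fixed final interval, this has probability at most $2g/2^{w-1}$.

Suppose that $x\notin L$ and Bob answers truthfully. If the search ends at $[i-1,i]$, then $a_i$ is false, either because level $i$ was queried and disputed or because $i=N$. By (4), Alice wins only if $a_i$ matches the true polynomial at $\alpha_i$. Again this has probability at most $2g/2^{w-1}$ for a fixed final interval.

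A union bound over final intervals bounds the error in both cases by $4gN/2^w\le1/4$. ∎

**Proof of Corollary 3.** Let $L\in\mathrm{DTIME}(2^{O(n)})$. It is decided in alternating space $O(n)$ and time $2^{cn}$ for some $c$ (Chandra, Kozen, and Stockmeyer 1981). Let $L'$ consist of the padded strings $x\#0^i$ with $x\in L$ whose total length $N$ satisfies $N^{k(N)}\ge2^{c|x|}$.

By Corollary 1, $L'\in\mathrm{QRG}[k]$, so by hypothesis $L'\in\mathrm{PSPACE}$. Since $k$ is nondecreasing and unbounded, the shortest valid padding has $N=2^{o(|x|)}$. Running the polynomial-space algorithm on it decides $L$ in space $2^{o(|x|)}$. ∎
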